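\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\msc}{m_{\mathrm{sc}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}

\title{No-gaps delocalization and the smallest eigenvector entries\\ of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how little mass an eigenvector of a real Wigner matrix can put on a set of coordinates. With high probability, every unit eigenvector has norm at least $N^{-\eps}(m/N)^{3/2}$ on every set of $m\ge m_0(\eps)$ coordinates. The exponent $3/2$ is optimal. For an individual eigenvector, anywhere in the spectrum, we also find the sharp constant and prove a Poisson limit for the smallest entries. The matrix entries are subgaussian and may be discrete.
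\end{abstract}

\section{Introduction}

Let $v$ be a unit eigenvector of an $N\times N$ random symmetric matrix $H$, and let $v_I$ be its restriction to a set $I$ of coordinates. If $H$ is a GOE matrix then $v$ is uniform on the sphere. Its smallest entries are then spaced about $\sqrt{\pi/2}\,N^{-3/2}$ apart in absolute value, and
\begin{equation}\label{eq:goe}
\min_{|I|=m}\|v_I\|^2\approx\frac{\pi}{6}\Big(\frac mN\Big)^3,\qquad 1\ll m\ll N .
\end{equation}
A lower bound on $\|v_I\|$ that holds for all $I$ of a given size is called \emph{no-gaps delocalization}. Rudelson and Vershynin \cite{RV2} proved that $\|v_I\|\gtrsim(m/N)^6$ for a wide class of matrices, including Wigner matrices. For discrete entries their result requires $m\gtrsim N^{6/7}$. Nearly optimal bounds were later found for non-symmetric matrices with independent entries \cite{LO,LT}. To our knowledge, the correct exponent for Wigner matrices has remained open, as has the size of the smallest entry of an eigenvector; see the survey \cite{OVW} for these questions.

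In this paper we answer both. We show that the exponent in \eqref{eq:goe} is valid for all eigenvectors and all sets of more than a bounded size. For each single eigenvector we show that the constant in \eqref{eq:goe} and the law of the smallest entries are also those of the GOE.

We describe the approach when a single row is removed. Let $M$ be the minor of $H$ without row and column $b$, with eigenvalues $\mu_j$ and eigenvectors $u_j$. Let $X/\sqrt N$ be the off-diagonal part of the removed column and put $g_j=u_j\cdot X$. An eigenvalue $\lambda$ of $H$ that is not one of the $\mu_j$ solves the secular equation
\begin{equation}\label{eq:secular}
\lambda-H_{bb}+\sum_j\frac{g_j^2}{N(\mu_j-\lambda)}=0 .
\end{equation}
Landon and Stojimirovic \cite{LS} apply \eqref{eq:secular} level by level to obtain multilevel limits for the extreme eigenvalues of spiked Gaussian matrices. They use two facts. The added rows are independent of the minor and, being Gaussian, are rotation invariant. Moreover, rigidity allows the sum to be split into a few nearby poles and a remainder that is under control.

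We apply the same scheme to eigenvectors. At a root of \eqref{eq:secular},
\[
v(a)=-\sqrt N\,v(b)\sum_j\frac{u_j(a)\,g_j}{N(\mu_j-\lambda)},\qquad a\neq b .
\]
So $K$ entries of $v$ are small when $K$ linear forms in $X$ are small at a zero of a quadratic form in $X$. Given $M$, this is a question about independent random variables. The difficulty is that the relevant events have probability about $N^{-K}$, with $K$ arbitrarily large, and $X$ may be discrete.

\subsection{Statement of main results}

\subsubsection{Definition of the model}

Fix a real subgaussian random variable $\xi$ with mean $0$ and variance $1$. A \emph{Wigner matrix} is a real symmetric $N\times N$ matrix $H$ for which the $\sqrt NH_{ab}$, $a\le b$, are independent copies of $\xi$. Uniform random signs are an example. We write $\lambda_1\le\dots\le\lambda_N$ for the eigenvalues and $v_1,\dots,v_N$ for orthonormal eigenvectors. Constants may depend on the law of $\xi$.

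\subsubsection{Main results}

\begin{thm}\label{thm:nogaps}
For all $\eps,D>0$ there are $m_0$ and $N_0$ such that for $N\ge N_0$ the following holds with probability at least $1-N^{-D}$. For every unit eigenvector $v$ of $H$ and every $I\subset\{1,\dots,N\}$ with $|I|\ge m_0$,
\[
\|v_I\|\ge N^{-\eps}\Big(\frac{|I|}{N}\Big)^{3/2}.
\]
\end{thm}

The second result shows in particular that $3/2$ cannot be lowered.

\begin{thm}\label{thm:poisson}
Let $i=i_N\in\{1,\dots,N\}$ be any deterministic sequence and let $v=v_i$.
\begin{enumerate}
\item[(a)] The point process $\sum_{a}\delta_{N^{3/2}|v(a)|}$ converges in distribution to a Poisson process on $[0,\infty)$ of intensity $\sqrt{2/\pi}$. In particular, for $t\ge0$,
\[
\pp\Big[N^{3/2}\min_a|v(a)|>t\Big]\to e^{-\sqrt{2/\pi}\,t}.
\]
\item[(b)] If $m\to\infty$ and $m/N\to0$, then $(N/m)^3\min_{|I|=m}\|v_I\|^2\to\pi/6$ in probability.
\end{enumerate}
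\end{thm}

Theorem \ref{thm:nogaps} is proved in Section \ref{sec:nogaps}. There we remove $K$ rows on which $v$ is small and one row on which it is large. The nearby poles are handled by a net, whose cost is affordable because there are only $O(\sqrt K)$ of them.

Theorem \ref{thm:poisson} is proved in Section \ref{sec:proof}, from the small ball asymptotics of Section \ref{sec:smallball}. These come from three arguments. At scales $N^{-c}$ we replace a small power of $N$ many rows by Gaussian ones and use rotation invariance. In the bulk, a Kac--Rice formula for \eqref{eq:secular} shows that the normalized small ball probability does not change below that scale. Near the edge, one pole dominates the secular equation.

We do not determine the smallest mass on sets of fewer than $m_0$ coordinates simultaneously over all eigenvectors. We also do not treat complex or non-centered entries.

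\subsection{Relation to other work}

The results of \cite{RV2} cover many more ensembles than ours, and for large sets they have exponentially small failure probabilities. Nguyen, Tao and Vu \cite{NTV} showed that eigenvectors of Wigner matrices have no vanishing entries, with high probability.

A fixed number of entries of $\sqrt Nv$ are known to be asymptotically Gaussian; see \cite{KY,TV} under moment matching and \cite{BY} in general. Such results address sets of size proportional to $N$. Benigni and Lopatto \cite{BL2} recently obtained quantitative versions, with explicit rates for smooth entries. The \emph{largest} entries are studied in \cite{BL1,BL2} and by Osman \cite{Os}. Theorem \ref{thm:poisson}(a) concerns the opposite extreme and needs a relative error $o(1)$ on events of probability $N^{-K}$.

Besides the scheme of \cite{LS}, we borrow several tools. The main one is the theorem of Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} that eigenvectors and resolvent vectors have no arithmetic structure. It builds on the Littlewood--Offord theory of \cite{RV1}, where one also finds the device of averaging over a large coordinate. Decoupling of quadratic forms is used as in \cite{CTV,Ve,CJMS}. The entry replacement with a cutoff on the eigenvalue gap is that of Tao and Vu \cite{TV}. Lemma \ref{lem:cluster} is a crude form of the repulsion estimates in \cite{ESY,NTV}, and the choice of rows in its proof is volume sampling \cite{AB}.

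\section{Preliminaries}

\subsection{Notation}

An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-N^{-D}$ for every $D$ and all large $N$, uniformly in any deterministic parameters. We write $x\preceq y$ if $x\le N^{o(1)}y$, with a deterministic $o(1)$. For an eigenvector $v$ we always put $w=\sqrt Nv$, with entries $w_a$ and restrictions $w_A$. We set
\[
\Delta_i=N\min_{k\ne i}|\lambda_k-\lambda_i|,\qquad \varrho(E)=\big(|2-|E||+N^{-2/3}\big)^{1/2}.
\]
The semicircle density and its Stieltjes transform are $\rho_{\rm sc}$ and $\msc$. We fix a smooth nonincreasing function $\theta$ on $[0,\infty]$ with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty]$.

\subsection{Known estimates}

The first input is rigidity \cite{EYY} together with the isotropic local law and delocalization \cite{BEKYY}. These are usually stated with $N^\eps$ in place of $\varphi$; the form below follows by letting $\eps\to0$ slowly.

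\begin{prop}\label{prop:local}
There is a sequence $\varphi=N^{o(1)}$, $\varphi\ge\log N$, such that for deterministic unit vectors $e,e'$ the following hold w.o.p.
\begin{enumerate}
\item[(i)] $\|H\|\le2+\varphi N^{-2/3}$, and the number of eigenvalues in any interval $J$ is within $\varphi$ of $N\int_J\rho_{\rm sc}$.
\item[(ii)] $|e\cdot v|^2\le\varphi/N$ for every unit eigenvector $v$.
\item[(iii)] For all $z=E+\ii\eta$ with $|E|\le3$ and $\varphi/N\le\eta\le1$,
\[
|e\cdot(H-z)^{-1}e'-\msc(z)\,e\cdot e'|\le\varphi\Big(\sqrt{\frac{\operatorname{Im}\msc(z)}{N\eta}}+\frac1{N\eta}\Big).
\]
\end{enumerate}
The same is true if the entries have different laws, with mean $0$, variance $1/N$ and a uniform subgaussian bound.
\end{prop}

\begin{prop}[{\cite[Section 4]{CJMS}, the master quasi-randomness theorem}]\label{prop:lcd}
There are $\alpha,\gamma,c>0$ such that for each deterministic unit vector $e$ the following holds with probability at least $1-2e^{-cN}$. Every unit vector $x$ that solves $Hx=sx+te$ for some $s,t\in[-4,4]$ satisfies
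\[
\dist(rx,\Z^N)\ge\min\{\gamma r,\sqrt{\alpha N}\}\qquad\text{for all }0<r<e^{cN}.
\]
\end{prop}

\begin{prop}\label{prop:gaps}
(i) \cite[Theorem 1.3]{CJMS} For all $i$ and $s\ge0$ we have $\pp[\Delta_i\le s]\le Cs+4e^{-cN}$.

(ii) \cite[Proposition 5.7]{BL1} For every $\eps>0$ we have $\pp[\Delta_i\le N^{-\eps}(N/i)^{1/3}]\to0$, uniformly in $i\le N/2$.
\end{prop}

We also use the Hanson--Wright inequality \cite{RV3}, and Esseen's inequality: for a random vector $Z\in\R^q$,
\begin{equation}\label{eq:esseen}
\sup_y\pp[|Z-y|\le\eta]\le C_q\,\eta^q\int_{|s|\le1/\eta}|\E e^{\ii s\cdot Z}|\dd s .
\end{equation}

\subsection{Removing rows}

Let $R$ be a set of boundedly many indices. Let $M$ be the minor of $H$ without the rows and columns in $R$, of size $n=N-|R|$. Up to a factor $1+O(1/N)$ it is a Wigner matrix, so the estimates above apply to it. Denote its ordered eigenvalues by $\mu_j$ and its eigenvectors by $u_j$.

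Let $h$ be the $R\times R$ block of $H$. For $a\in R$ let $X_a\in\R^n$ be column $a$ of $\sqrt NH$ without its entries in $R$. Then $M$, $h$ and the $X_a$ are independent. Put $g_j=(u_j\cdot X_a)_{a\in R}$. W.o.p.\ $|g_j|\le\varphi$ for all $j$, and $\|h\|\le\varphi N^{-1/2}$.

If $Hv=\lambda v$ and $v'$ is the restriction of $v$ to the complement of $R$, then
\begin{equation}\label{eq:eig}
N(\mu_j-\lambda)\,u_j\cdot v'=-g_j\cdot w_R,\qquad (X_a\cdot v')_{a\in R}=(\lambda-h)w_R .
\end{equation}
The matrix form of \eqref{eq:secular} is the Schur complement
\begin{equation}\label{eq:schur}
S(z)=z-h+\sum_j\frac{g_jg_j^T}{N(\mu_j-z)},\qquad S(z)^{-1}=\sum_k\frac{(w_k)_R(w_k)_R^T}{N(z-\lambda_k)},
\end{equation}
where $w_k=\sqrt Nv_k$. The second matrix is the $R\times R$ block of $(z-H)^{-1}$, and $\det(z-H)=\det(z-M)\det S(z)$.

For real $E\notin\spec M$ we write
\[
a_j=N(\mu_j-E),\qquad B=\sum_j\frac{u_ju_j^T}{a_j}=\frac1N(M-E)^{-1}.
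\]
On the event of Proposition \ref{prop:local}(i), for $p=1,2$,
\begin{equation}\label{eq:sums}
\sum_{|a_j|\ge s}|a_j|^{-p}\preceq s^{-p}\quad(0<s\le1),\qquad \sum_{|a_j|\ge s}a_j^{-2}\preceq s^{-1}\quad(s\ge1).
\end{equation}
The same bounds hold for the eigenvalues of $H$.

\subsection{Characteristic functions}

Let $\chi(u)=\E e^{\ii u\xi}$ and let $\bar\xi$ be the difference of two independent copies of $\xi$. For a real vector $x$ define
\[
\Psi(x)=\sum_k\big(1-|\chi(x_k)|^2\big)=2\,\E\sum_k\sin^2(x_k\bar\xi/2).
\]
Then $\prod_k|\chi(x_k)|\le e^{-\Psi(x)/2}$ and $\Psi(x)\le\|x\|^2$. Each coordinate contributes at most $1$ to $\Psi$, and $\sqrt\Psi$ is even and subadditive. If $\|x\|_\infty$ is below a small constant, then $\Psi(x)\ge\|x\|^2/2$.

\begin{lem}\label{lem:psi}
Let $e\in\R^n$ be a deterministic unit vector. W.o.p., for all $E\notin\spec M$ with $|E|\le2+2\varphi N^{-2/3}$ we have $\|Be\|^2\succeq\varrho(E)^2/N$, and
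\begin{equation}\label{eq:psi}
\Psi(x)\ge c\min\{\|x\|^2,N\}
\end{equation}
for every multiple $x$ of $Be$ with $\|x\|\le e^{\sqrt N}$. The bound \eqref{eq:psi} also holds w.o.p.\ for all such multiples of eigenvectors of $M$.
\end{lem}

\begin{proof}
Take $\eta=\varphi^4/(N\varrho(E))$. Then $\operatorname{Im}\msc(E+\ii\eta)\gtrsim\varrho(E)$, and the error in Proposition \ref{prop:local}(iii) is of smaller order than $\operatorname{Im}\msc$. Hence
\[
\|(M-E)^{-1}e\|^2\ge\eta^{-1}\operatorname{Im}\,e\cdot(M-E-\ii\eta)^{-1}e\gtrsim N\varrho(E)^2\varphi^{-4}.
\]
This is the first claim. It shows that $y=Be/\|Be\|$ solves $My=Ey+te$ with $t=o(1)$, so Proposition \ref{prop:lcd} applies to $y$. It applies to eigenvectors with $t=0$. Finally $\Psi(x)\ge8\,\E\dist(x\bar\xi/2\pi,\Z^n)^2$, and $\pp[1\le|\bar\xi|\le C]>0$ for some $C$. This gives \eqref{eq:psi}.
\end{proof}

The next lemma is proved in Appendix \ref{app:cluster}. What matters is that its exponent is quadratic in $q$.

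\begin{lem}\label{lem:cluster}
Let $0<\eps<1/10$ and $q\ge1$. The probability that some interval of length $3N^{-1-\eps}$ contains $2q$ eigenvalues of $H$ is at most $C_qN^{q+2-\eps q^2}$ for large $N$.
\end{lem}

\section{Lower bound for all eigenvectors}\label{sec:nogaps}

\begin{prop}\label{prop:upper}
Let $0<\eps<1/100$ and let $K$ be large enough depending on $\eps$. For large $N$, every set $A$ of $K$ indices and every $\delta\in[N^{-2},1]$,
\[
\pp\Big[\text{some unit eigenvector has }\max_{a\in A}|w_a|\le\delta\Big]\le(N^{4\eps}\delta)^K .
\]
\end{prop}

\begin{proof}
We may assume $\delta<N^{-4\eps}$. Put $q=\lceil3\sqrt{K/\eps}\rceil$ and $\ell=2q$. For $K$ large we have $q+2\le K$ and $8+11\ell\le\eps K$.

Suppose $v$ is such an eigenvector, with eigenvalue $\lambda$. Since $\|v\|=1$, there is $b\notin A$ with $|w_b|\ge1$. Remove the rows $R=A\cup\{b\}$. We work on the event that, for every $b$, Proposition \ref{prop:local}(i), (ii) hold for $H$ and $M$ with $e$ any coordinate vector, the bounds on $g_j$ and $h$ hold, and no interval of length $2N^{-1-\eps}$ contains $\ell$ eigenvalues of $M$. By Lemma \ref{lem:cluster} this event fails with probability $O(N^{-2K})$.

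\emph{Step 1: reduction to a net.} Let $x_*=-v'/w_b$. By delocalization,
\[
(4\varphi)^{-1/2}\le\|x_*\|\le1,\qquad \|x_*\|_\infty\le\sqrt{\varphi/N}.
\]
By \eqref{eq:eig},
\begin{equation}\label{eq:xstar}
N(\mu_j-\lambda)\,u_j\cdot x_*=u_j\cdot X_b+O(\varphi\delta),\qquad X_a\cdot x_*=H_{ab}+O(\delta)\quad(a\in A).
\end{equation}
At least $2N-1$ points of $N^{-6}\Z$ lie within $N^{-5}$ of $\lambda$, and each $\mu_j$ is within $N^{-7}$ of at most one of them. So we can choose $E\in N^{-6}\Z$ with $|E-\lambda|\le N^{-5}$ and $\dist(E,\spec M)\ge N^{-7}$.

Define $a_j$ and $B$ at this $E$, and let $\mathcal N=\{j:|a_j|\le N^{-\eps}\}$. Then $|\mathcal N|<\ell$. For $j\notin\mathcal N$, the first equation in \eqref{eq:xstar} gives
\[
u_j\cdot(x_*-BX_b)=O(\varphi\delta/|a_j|).
\]
For $j\in\mathcal N$ the left side is at most $1+\varphi N^6$ in absolute value, and we round it to a point $c_j\in N^{-3}\Z\cap[-N^7,N^7]$. Put
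\begin{equation}\label{eq:x}
x=BX_b+\sum_{j\in\mathcal N}c_ju_j .
\end{equation}
By \eqref{eq:sums}, $\sum_j|u_j\cdot(x-x_*)|\preceq N^\eps\delta$. Since $|g_j|\le\varphi$ and $\|u_j\|_\infty^2\le\varphi/N$, we conclude that
\begin{equation}\label{eq:event}
\|x\|\ge N^{-\eps/2},\qquad\|x\|_\infty\le N^{-1/2+\eps/2},\qquad|X_a\cdot x-H_{ab}|\le N^{2\eps}\delta\quad(a\in A).
\end{equation}
We list the $c_j$ in increasing order of $j$ and pad with zeros to get a vector $c\in\R^\ell$. There are at most $N^{8+11\ell}\le N^{\eps K}$ choices of $(b,E,c)$, and $|E|\le2+2\varphi N^{-2/3}$.

\emph{Step 2: one point of the net.} Fix $(b,E,c)$. All probabilities in this step are restricted to the event, depending only on $M$, that $\dist(E,\spec M)\ge N^{-7}$ and $|\mathcal N|<\ell$. The vector \eqref{eq:x} is a function of $M$ and $X_b$. Let $\Pi(s)=\prod_k|\chi(sx_k)|$.

If the first two bounds in \eqref{eq:event} hold and $|s|\le N^{1/2-\eps}$, then $\Pi(s)\le\exp(-s^2N^{-\eps}/4)$.

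Now let $N^{1/2-\eps}\le|s|\le N^2$. Let $Y\in\R^n$ have independent entries distributed as $\bar\xi$, independent of $H$. Then $\Pi(s)^2=\E_Ye^{\ii sY\cdot x}$. Averaging over $X_b$ first, we get
\[
\E_{X_b}\Pi(s)^2\le\E_Y\big|\E_{X_b}e^{\ii sX_b\cdot BY}\big|\le\E_Ye^{-\Psi(sBY)/2}.
\]
The coefficients $c_j$ have dropped out. W.o.p.\ $\|Y\|^2\asymp N$. Lemma \ref{lem:psi} with $e=Y/\|Y\|$ then gives $\|BY\|^2\succeq N^{-2/3}$ and $\Psi(sBY)\succeq N^{1/3-2\eps}$ w.o.p. So $\E\,\Pi(s)\le N^{-D}$ for every $D$. By Markov's inequality, the integral of $\Pi$ over this range of $s$ is at most $1$ w.o.p.

Given $M$, $h$ and $X_b$, the $K$ vectors $X_a$ are independent. By \eqref{eq:esseen}, the probability of \eqref{eq:event} is therefore at most $(CN^{5\eps/2}\delta)^K+N^{-D}$. Summing over the net gives a total of $C(N^{7\eps/2}\delta)^K+O(N^{-2K})$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nogaps}]
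Take $\eps$ and $K$ as in Proposition \ref{prop:upper}, with $\eps K>D+2$. For $K\le k\le N$ put $\delta_k=N^{-5\eps}k/N$. If some eigenvector has $k$ entries with $|w_a|\le\delta_k$, then the event in Proposition \ref{prop:upper} occurs for at least $\binom kK$ sets $A$. By Markov's inequality this has probability at most
\[
\binom NK\binom kK^{-1}(N^{4\eps}\delta_k)^K\le(eN^{-\eps})^K.
\]
So with probability at least $1-N^{-D}$ it happens for no $k$.

Let $|I|=m\ge2K$ and $k=\lceil m/2\rceil$. Then every eigenvector has at least $m/2$ entries in $I$ with $|w_a|>\delta_k$. Thus $\|v_I\|^2\ge N^{-10\eps}m^3/(8N^3)$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Small ball asymptotics}\label{sec:smallball}

In this section $v=v_i$, $\Delta=\Delta_i$, and $A$ is a set of $K$ indices. A \emph{test function} is a function $F(y)=f(y_1^2,\dots,y_K^2)$ with $f\in C_c^\infty(\R^K)$ and $f\ge0$. We put
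\[
\mathcal P(\delta,\Lambda)=\delta^{-K}\,\E\big[F(w_A/\delta)\1\{\Delta\ge\Lambda\}\big],\qquad \mathcal I(F)=(2\pi)^{-K/2}\int_{\R^K}F .
\]
By permutation invariance, $\mathcal P$ does not depend on the choice of $A$.

\begin{prop}\label{prop:main}
Suppose that $\delta\to0$ with $\delta\ge N^{-2}$, and that $\log\min\{i,N+1-i\}/\log N$ converges. For every $K_0$ there is a sequence $\Lambda>0$ such that $\pp[\Delta\ge\Lambda]\to1$ and $\mathcal P(\delta,\Lambda)\to\mathcal I(F)$ for all $K\le K_0$ and all test functions $F$.
\end{prop}

The case where the limit of the ratio is $1$ is treated in Section \ref{sec:bulk}, and the remaining case in Section \ref{sec:edge}.

\subsection{Coarse scales}

\begin{lem}\label{lem:coarse}
For each $K$ there is $c_K>0$ such that $\mathcal P(\delta,N^{-c})\to\mathcal I(F)$ whenever $c>0$ is fixed, $\delta\to0$ and $\delta\ge N^{-c_K}$.
\end{lem}

\begin{proof}
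Let $c_1>0$ be a small absolute constant and put $c_K=c_1/(5K+5)$. Let $U\supset A$ be a set of $r=\lceil N^{c_1}\rceil$ indices. For $0<c'\le c_1$ define
\[
Q=\sum_{k\ne i}\frac1{N^2(\lambda_k-\lambda_i)^2},\qquad\Theta=\theta(N^{-c'}Q)\;\theta\big(N^{c_1/2}(r^{-1}|w_U|^2-1)^2\big).
\]
By \eqref{eq:sums}, $Q\preceq1+\Delta^{-2}$ w.o.p. By permutation invariance, $|w_U|^2$ has the same law as for a uniformly random $U$. Given $w$, the quantity $r^{-1}|w_U|^2$ then has mean $1$ and variance at most $\|w\|_\infty^2/r$. With Proposition \ref{prop:gaps}(i) we obtain
\begin{equation}\label{eq:theta}
\pp[\Theta<1]\preceq N^{-c'/2}.
\end{equation}

Let $\tilde H$ be obtained from $H$ by replacing the entries in the rows and columns $U$ by independent centered Gaussians, of variance $1/N$ off the diagonal and $2/N$ on it. We make the replacements one entry at a time. Let $\Phi$ be either $\Theta$ or $F(w_A/\delta)\Theta$. By Lemma \ref{lem:deriv}, the first three derivatives of $\Phi$ in the entry being replaced are at most $N^{Cc_1}$. By Taylor's theorem each of the at most $rN$ off-diagonal replacements changes $\E\Phi$ by $O(N^{-3/2+Cc_1})$. Each of the $r$ diagonal ones changes it by $O(N^{-1+Cc_1})$. So if $c_1$ is small,
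\[
|\E\Phi(H)-\E\Phi(\tilde H)|\le N^{-1/4}.
\]

The law of $\tilde H$ is invariant under rotations of the coordinates in $U$, and these rotations preserve $\Theta$. In computing $\E\Phi(\tilde H)$ we may therefore replace $w_U$ by $|w_U|Z/|Z|$, where $Z\in\R^U$ is an independent standard Gaussian vector. When $\Theta\ne0$ we have $|w_U|^2=r(1+O(N^{-c_1/4}))$. Since $F$ is Lipschitz, replacing $|w_U|/|Z|$ by $1$ costs $O(\delta^{-1}N^{-c_1/4})$. Returning to $H$, we find
\[
\E[F(w_A/\delta)\Theta]=\E\Theta\cdot\E F(Z_A/\delta)+O(\delta^{-1}N^{-c_1/4})=\delta^K(\mathcal I(F)+o(1)).
\]
If $c'=\min\{c,c_1\}$, then $\Theta\le\1\{\Delta\ge N^{-c}\}$, which gives the lower bound on $\mathcal P$. If $c'=c_1$, then $\pp[\Theta<1]=o(\delta^K)$ by \eqref{eq:theta}, which gives the upper bound.
\end{proof}

\subsection{Approximation in the bulk}\label{sec:bulk}

Assume that $\min\{i,N+1-i\}=N^{1-o(1)}$. We remove a single row $b\notin A$ and write $X=X_b$. For real $E\notin\spec M$ define
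\[
S=E-h+X\cdot BX,\qquad V=N^{-1}+X\cdot B^2X,\qquad L=\sqrt N\,(BX)_A,\qquad d(E)=\min_j|a_j|.
\]
Then $\partial_ES=NV\ge1$. By interlacing, $S$ has a zero in $(\mu_{i-1},\mu_i)$ exactly when $\lambda_i\notin\spec M$, and the zero is then $\lambda_i$. In that case \eqref{eq:eig} gives
\begin{equation}\label{eq:wb}
w_b^2=1/V(\lambda_i),\qquad w_A=-w_bL(\lambda_i).
\end{equation}
By rigidity, w.o.p.\ $N(\mu_i-\mu_{i-1})\preceq1$, and all $E\in(\mu_{i-1},\mu_i)$ satisfy $|E|\le2$ and $\varrho(E)\succeq1$.

For $t,\tau\in\R$ and $s\in\R^A$ let
\[
\Xi(t,s,\tau)=\E_X\exp\big(\ii(tS+s\cdot L+\tau V)\big).
\]

\begin{lem}\label{lem:decay}
Fix $0<c<1/200$ and $C_0,D>0$. Suppose that $|E|\le2$, $\varrho(E)\succeq1$, $|\tau|\le N^{3c}$ and $2N^{70c}\le|t|+|s|\le N^{C_0}$. Then for large $N$,
\[
\E\big[\1\{d(E)\ge N^{-3c}/2\}\,|\Xi(t,s,\tau)|\big]\le N^{-D}.
\]
\end{lem}

\begin{proof}
Up to a constant, the phase is $x\cdot X+X\cdot PX$, where $P=tB+\tau B^2$ and $x=\sqrt NBs$. Here $s$ is extended by zero to a vector in $\R^n$. By \eqref{eq:sums} we may assume $\sum_j|a_j|^{-p}\preceq N^{3pc}$ for $p=1,2$.

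\emph{Case 1: $|t|\ge N^{30c}$.} Let $J$ be a fixed set of $\lceil N^{1-10c}\rceil$ indices. Let $X'$ be an independent copy of $X$, and let $Y$ equal $X-X'$ on $J$ and zero elsewhere. By Cauchy--Schwarz in the variables outside $J$,
\[
|\Xi|^2\le\E_{X_{J^c}}\big|\E_{X_J}e^{\ii(x\cdot X+X\cdot PX)}\big|^2\le\E_Y\prod_{k\notin J}|\chi(2(PY)_k)|\le\E_Ye^{-\Psi((2PY)_{J^c})/2}.
\]
W.o.p.\ $\|Y\|^2\asymp N^{1-10c}$. As $Y$ is independent of $M$, Proposition \ref{prop:local}(ii) and Lemma \ref{lem:psi} show that w.o.p.
\[
\|BY\|\succeq N^{-5c},\qquad\|BY\|_\infty\preceq N^{-1/2-2c},\qquad\|\tau B^2Y\|\preceq N^{9c}.
\]
Let $y=2tBY$. Then $\|y\|^2\succeq N^{50c}$ and $\|y\|_\infty^2\preceq N^{6c-1}\|y\|^2$. Consequently
\[
\Psi(y_J)\le|J|\min\{1,\|y\|_\infty^2\}\preceq N^{-4c}\min\{N,\|y\|^2\}.
\]
Comparing with \eqref{eq:psi}, we get $\Psi(y_{J^c})\succeq N^{50c}$. By subadditivity of $\sqrt\Psi$, the same lower bound holds for $\Psi((2PY)_{J^c})$. This settles Case 1.

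\emph{Case 2: $|t|<N^{30c}$.} Now $|s|\ge N^{70c}$, so $\Psi(x)\succeq N^{140c}$ w.o.p.\ by Lemma \ref{lem:psi}. Split the indices into at most $2N^{35c}$ blocks of size at most $N^{1-35c}$. One block $J$, which depends only on $M$, has $\Psi(x_J)\succeq N^{105c}$.

The absolute values of the eigenvalues of $P$ have sum $\preceq N^{33c}$. By delocalization its entries are $\preceq N^{33c-1}$. Condition on $X_{J^c}$. Up to a constant the phase is then $y\cdot X_J+X_J\cdot P_{JJ}X_J$, where $y=x_J+2P_{JJ^c}X_{J^c}$. By Hanson--Wright, $\|y-x_J\|\preceq N^{33c}$ w.o.p., and so $\Psi(y)\ge N^{100c}$.

The trace and the Hilbert--Schmidt norm of $P_{JJ}$ are $\preceq N^{-2c}$. Hence $\E|X_J\cdot P_{JJ}X_J|^k\le C_kN^{-ck}$ for each $k$. Expand $\exp(\ii X_J\cdot P_{JJ}X_J)$ to order $k-1$. The remainder contributes $O(N^{-ck})$. The Taylor polynomial is a combination of monomials, each involving at most $2k$ variables, whose coefficients have absolute sum $O(N^{2k})$. By independence, the expectation of such a monomial times $e^{\ii y\cdot X_J}$ is at most $C_ke^{-(\Psi(y)-2k)/2}$ in absolute value. Taking $k$ large completes the proof.
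\end{proof}

Fix a small $c>0$. Put $\psi(V)=\theta(N^{-c}V)\,\theta(N^{-c}/V)$ and define
\[
\Omega_b=w_b^2\,\psi(w_b^{-2})\,\theta\big(N^{-3c}/d(\lambda_i)\big),\qquad\Gamma_c(\delta)=\delta^{-K}\E[F(w_A/\delta)\Omega_b].
\]
We set $\Omega_b=0$ if $\lambda_i\in\spec M$. The factor $w_b^2$ will cancel the Jacobian in the Kac--Rice formula. We first show that the weight $\Omega_b$ changes little.

\begin{lem}\label{lem:sandwich}
Uniformly in $\delta\in[N^{-2},1]$,
\[
(1-o(1))\,\mathcal P(\delta,N^{-c})-o(1)\le\Gamma_c(\delta)\le(1+o(1))\,\mathcal P(\delta,N^{-4c}).
\]
\end{lem}

\begin{proof}
By permutation invariance we may replace $\Omega_b$ by its average over $b\notin A$. If $\Omega_b\ne0$, then $d(\lambda_i)\ge N^{-3c}/2$, and so $\Delta\ge N^{-4c}$ by interlacing. Since $\sum_bw_b^2=N$, the upper bound follows.

For the lower bound, suppose that $\Delta\ge N^{-c}$ and $w_b^2\ge N^{-c}$. For $z=\lambda_i+\zeta/N$ with $|\zeta|\le N^{-3c}$, the second formula in \eqref{eq:schur}, delocalization and \eqref{eq:sums} give w.o.p.
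\[
|\zeta S(z)^{-1}-w_b^2|\preceq N^{-2c}.
\]
So $\det(z-M)=\det(z-H)S(z)^{-1}$ has no zero in this disc. Thus $d(\lambda_i)\ge N^{-3c}$ and $\Omega_b=w_b^2$. The indices $b$ that lie in $A$ or have $w_b^2<N^{-c}$ contribute $o(N)$ to $\sum_bw_b^2$. Hence the average of $\Omega_b$ is at least $1-o(1)$ on $\{\Delta\ge N^{-c}\}$, outside an event of probability $O(N^{-D})$.
\end{proof}

\begin{lem}\label{lem:scale}
There is $C_1=C_1(K)$ such that for $0<c<1/200$ and $\delta,\delta'\in[N^{-2},1]$,
\[
|\Gamma_c(\delta)-\Gamma_c(\delta')|\le N^{C_1c}(\delta+\delta')+O(N^{-1}).
\]
\end{lem}

\begin{proof}
Let $\mathcal F(y,V)=F(y/\sqrt V)\psi(V)$ for $V>0$, extended by zero. Let $\omega\ge0$ be a smooth function of compact support and integral $1$, and put $\sigma=N^{-2K-5}$. We claim that w.o.p.
\begin{equation}\label{eq:kr}
F(w_A/\delta)\Omega_b=N\int_{\mu_{i-1}}^{\mu_i}\frac1\sigma\,\omega\Big(\frac S\sigma\Big)\mathcal F\Big(\frac L\delta,V\Big)\theta\Big(\frac{N^{-3c}}{d(E)}\Big)\dd E+O(\sigma N^4).
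\end{equation}
To see this, change variables from $E$ to $S$, using $\dd S=NV\dd E$. The integral becomes the average of
\[
V^{-1}\mathcal F(L/\delta,V)\,\theta(N^{-3c}/d(E))
\]
against $\sigma^{-1}\omega(S/\sigma)\dd S$. This function vanishes near both ends of the interval, and we extend it by zero outside the range of $S$. It is Lipschitz in $S$ with constant $O(N^4)$, because $|g_j|\le\varphi$, $d(E)\ge N^{-3c}/2$ on its support, and $\partial_ES\ge1$. By \eqref{eq:wb} its value at $S=0$ is the left side of \eqref{eq:kr}. This proves the claim. Both sides of \eqref{eq:kr} are bounded by a power of $N$, so exceptional events can be ignored when we take expectations.

Let $\mathcal T$ be the event, depending only on $M$, that the rigidity bounds after \eqref{eq:wb} hold. Normalize Fourier transforms so that $f(y)=\int\hat f(s)e^{\ii s\cdot y}\dd s$. Then, up to an error $O(N^{-1})$,
\[
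\Gamma_c(\delta)=\E\Big[\1_{\mathcal T}\,N\int_{\mu_{i-1}}^{\mu_i}\theta\Big(\frac{N^{-3c}}{d(E)}\Big)\int\hat\omega(\sigma t)\,\hat{\mathcal F}(\delta s,\tau)\,\Xi(t,s,\tau)\dd t\dd s\dd\tau\dd E\Big].
\]
The function $\mathcal F$ is supported in a ball of radius $O(N^c)$, and its derivatives of order $k$ are $O(N^{2ck})$. So for every $p$,
\[
|\hat{\mathcal F}(s,\tau)|+|\nabla\hat{\mathcal F}(s,\tau)|\le C_pN^{(K+2)c}\big(1+N^{-2c}(|s|+|\tau|)\big)^{-p}.
\]
At a cost $O(N^{-D})$ we may therefore restrict to $|\tau|\le N^{3c}$ and $|t|+|s|\le N^{2K+6}$. By Lemma \ref{lem:decay} and Fubini's theorem, we may further restrict to $|t|+|s|\le2N^{70c}$.

The remaining domain does not depend on $\delta$ and has volume at most $N^{Cc}$, where $C=C(K)$. On it,
\[
|\hat{\mathcal F}(\delta s,\tau)-\hat{\mathcal F}(\delta's,\tau)|\le N^{Cc}(\delta+\delta').
\]
Since $|\Xi|\le1$ and $N(\mu_i-\mu_{i-1})\preceq1$ on $\mathcal T$, the lemma follows.
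\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} in the bulk]
Choose $c<1/200$ so that $(C_1(K)+1)c\le c_K$ for all $K\le K_0$, and take $\Lambda=N^{-c}$. Then $\pp[\Delta\ge\Lambda]\to1$ by Proposition \ref{prop:gaps}(i).

Fix $K$ and put $\delta_0=N^{-c_K}$. For $\delta\ge\delta_0$ the claim is Lemma \ref{lem:coarse}, so let $\delta\le\delta_0$. Let $c'$ be $c$ or $c/4$. Lemmas \ref{lem:coarse} and \ref{lem:sandwich} give $\Gamma_{c'}(\delta_0)\to\mathcal I(F)$. Lemma \ref{lem:scale} then gives $\Gamma_{c'}(\delta)\to\mathcal I(F)$. By Lemma \ref{lem:sandwich} once more,
\[
(1-o(1))\,\Gamma_{c/4}(\delta)\le\mathcal P(\delta,N^{-c})\le(1+o(1))\,\Gamma_c(\delta)+o(1),
\]
and the claim follows.
\end{proof}

\subsection{Approximation at the edge}\label{sec:edge}

Replacing $H$ by $-H$ if necessary, we may assume that $i\le N^{1-3\kappa}$ for a fixed $\kappa>0$. Take $\Lambda=N^{\kappa/2}$. We now remove the rows $R=A$. Let $\Delta^M$ be the analogue of $\Delta$ for the eigenvalue $\mu_i$ of $M$. By Proposition \ref{prop:gaps}(ii), the events $\{\Delta\ge\Lambda\}$ and $\{\Delta^M\ge\Lambda^{3/2}\}$ have probability tending to $1$.

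\begin{lem}\label{lem:edge}
Fix $C>0$. The following hold w.o.p., with deterministic error terms.
\begin{enumerate}
\item[(i)] If $\Delta\ge\Lambda$ and $|w_A|\le C\delta$, then $g_i=\pm w_A+o(\delta)$.
\item[(ii)] If $\Delta^M\ge\Lambda^{3/2}$ and $|g_i|\le C\delta$, then $\Delta\ge\Lambda$ and $w_A=\pm g_i+o(\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
By rigidity, $\lambda_i$ and $\mu_i$ are $-2+o(1)$. Since $\msc(-2)=1$, Proposition \ref{prop:local}(iii) shows that $S(z)=-I+o(1)$ whenever $\operatorname{Re}z$ is $\lambda_i$ or $\mu_i$ and $\Lambda^{1/2}\le N\operatorname{Im}z\le\Lambda$. Here $I$ is the identity matrix.

(i) Put $z=\lambda_i+\zeta/N$. By \eqref{eq:schur}, $S^{-1}=T(\zeta)+w_Aw_A^T/\zeta$, where $T$ is the sum over $k\ne i$. At $\zeta=\ii\Lambda^{1/2}$ we get $T=-I+o(1)$. By delocalization and \eqref{eq:sums}, $\|T'\|\preceq\Lambda^{-1}$ for $|\zeta|\le\Lambda^{1/2}$. Hence $T=-I+o(1)$ on that whole disc.

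We apply Lemma \ref{lem:det} and the identity $\det(z-M)=\det(z-H)\det S^{-1}$. They show that $M$ has exactly one eigenvalue $\mu_j$ in the disc, located at $\zeta=o(1)$. The residue of $S$ there is $-g_jg_j^T$, so $g_j=\pm w_A+o(\delta)$.

At $\zeta=-1$ the matrix $S$ is negative definite. Inertia is additive under Schur complements, so $H$ and $M$ have equally many eigenvalues below this point. Hence $j=i$.

(ii) Put $z=\mu_i+\zeta/N$ and write $S=T(\zeta)-g_ig_i^T/\zeta$. At $\zeta=\ii\Lambda$ we get $T=-I+o(1)$. Since $|g_j|\le\varphi$, \eqref{eq:sums} gives $\|T'\|\preceq\Lambda^{-3/2}$ for $|\zeta|\le2\Lambda$. So $T=-I+o(1)$ on that disc.

By Lemma \ref{lem:det}, $H$ has exactly one eigenvalue in the disc, located at $\zeta=o(1)$. It is $\lambda_i$ by the same inertia count, and so $\Delta\ge\Lambda$. The residue of $S^{-1}$ there is $w_Aw_A^T$, which gives $w_A=\pm g_i+o(\delta)$.
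\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} at the edge]
Let $F_1$ be a test function equal to $1$ on a neighborhood of the support of $F$. By Lemma \ref{lem:edge}, w.o.p.
\[
\big(F-o(1)F_1\big)(g_i/\delta)\,\1\{\Delta^M\ge\Lambda^{3/2}\}\le F(w_A/\delta)\1\{\Delta\ge\Lambda\}\le\big(F+o(1)F_1\big)(g_i/\delta).
\]
Condition on $M$. For any test function $F$,
\[
\delta^{-K}\E[F(g_i/\delta)\mid M]=\int\hat F(\delta s)\prod_{a\in A}\E\big[e^{\ii s_aX_a\cdot u_i}\mid M\big]\dd s .
\]
W.o.p.\ $u_i$ is delocalized, so each factor converges to $e^{-s_a^2/2}$ by the central limit theorem. By Lemma \ref{lem:psi}, w.o.p.\ each factor is also at most $e^{-c\min\{s_a^2,N\}}$ for $|s_a|\le N^3$. As $\delta\ge N^{-2}$ and $\hat F$ decays rapidly, the region $|s|>\sqrt N$ is negligible. By dominated convergence the integral tends to $\mathcal I(F)$, uniformly over such $M$. The event $\{\Delta^M\ge\Lambda^{3/2}\}$ depends only on $M$, so the claim follows.
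\end{proof}

\section{Proof of Theorem \ref{thm:poisson}}\label{sec:proof}

It suffices to argue along subsequences, so we may assume that $i$ satisfies the hypothesis of Proposition \ref{prop:main}. Let $f$ be a test function of one variable with $0\le f\le1$, and put $\nu=\mathcal I(f)=\sqrt{2/\pi}\int_0^\infty f$.

(a) Take $\delta=1/N$. Fix $k$, and let $\mathcal E=\{\Delta\ge\Lambda\}$ be given by Proposition \ref{prop:main} with $K_0=2k+1$. Let $e_K$ be the $K$th elementary symmetric polynomial in the numbers $f(Nw_a)$. For $K\le K_0$,
\[
\E[e_K\1_{\mathcal E}]=\binom NKN^{-K}(\nu^K+o(1))\to\frac{\nu^K}{K!}.
\]
The Bonferroni inequalities state that
\[
\sum_{K=0}^{2k+1}(-1)^Ke_K\le\prod_a\big(1-f(Nw_a)\big)\le\sum_{K=0}^{2k}(-1)^Ke_K .
\]
The product lies in $[0,1]$, and $\pp[\mathcal E]\to1$. Letting $N\to\infty$ and then $k\to\infty$, we find that its expectation tends to $e^{-\nu}$. This is the generating functional of the Poisson process in the statement. Since $N|w_a|=N^{3/2}|v(a)|$, part (a) follows.

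(b) Take $\delta=m/N$ and $K_0=2$, and let $\mathcal Z=\sum_af(w_a/\delta)$. Proposition \ref{prop:main} gives
\[
\E[\mathcal Z\1_{\mathcal E}]=m(\nu+o(1)),\qquad\E[\mathcal Z^2\1_{\mathcal E}]=m^2(\nu^2+o(1))+O(m).
\]
So $\mathcal Z/m\to\nu$ in probability. Approximating indicator functions from above and below, we get for every $t>0$
\[
m^{-1}\#\{a:|w_a|\le t\delta\}\to\sqrt{2/\pi}\;t .
\]
Thus for each $u\in(0,1]$, the $\lceil um\rceil$th smallest of the numbers $|w_a|/\delta$ tends to $\sqrt{\pi/2}\,u$ in probability. These order statistics are monotone in $u$, and therefore
\[
\min_{|I|=m}\|v_I\|^2=\frac{m\delta^2}{N}\Big(\int_0^1\frac\pi2u^2\dd u+o(1)\Big)=\Big(\frac\pi6+o(1)\Big)\Big(\frac mN\Big)^3
\]
in probability. \qed

\appendix

\section{Estimates on eigenvalues and eigenvectors}

\subsection{Proof of Lemma \ref{lem:cluster}}\label{app:cluster}

Put $\eta=2N^{-\eps}$, and assume $\|H\|\le5/2$, which holds w.o.p. If the event in the lemma occurs, then for some $E\in N^{-2}\Z\cap[-3,3]$ the window $[E-\eta/N,E+\eta/N]$ contains $2q$ eigenvalues. Take orthonormal eigenvectors for $q$ of them. Let $W$ be the $N\times q$ matrix whose columns are these vectors multiplied by $\sqrt N$. For a set $R$ of $q$ rows, let $W_R$ be the corresponding square submatrix.

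By Cauchy--Binet, $\sum_R(\det W_R)^2=N^q$. If $W_R$ is invertible, then $(\det W_R)^2\|W_R^{-1}\|_{\rm HS}^2$ is the sum of the squares of its minors of order $q-1$. Summed over $R$, these squares total at most $qN^q$, again by Cauchy--Binet. So some $R$ has $\|W_R^{-1}\|^2\le q$.

Remove these rows. By interlacing, $M$ has at least $q$ eigenvalues in the window. For each such $\mu_j$, \eqref{eq:eig} shows that all entries of $W_R^Tg_j$ are at most $2\eta$ in absolute value. Hence $|g_j|\le2q\eta$.

Now fix $E$ and $R$, condition on $M$, and consider the lowest $q$ eigenvalues $\mu_j$ in the window. We may assume that the $u_j$ are delocalized. For $|s|\le1/\eta$ we then have $\|\sum_js_ju_j\|_\infty=o(1)$. So the characteristic function of $(u_j\cdot X_a)_j\in\R^q$ is at most $e^{-|s|^2/4}$ in this range. By \eqref{eq:esseen}, all entries of this vector are at most $2q\eta$ in absolute value with probability $O(\eta^q)$. The $q$ rows $a\in R$ are independent, which gives $O(\eta^{q^2})$. Summing over the $O(N^{q+2})$ choices of $E$ and $R$ proves the lemma. \qed

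\subsection{Derivative bounds}

\begin{lem}\label{lem:deriv}
In the proof of Lemma \ref{lem:coarse}, consider any intermediate matrix, and let $H(t)$ be obtained from it by setting one symmetric pair of entries (or one diagonal entry) equal to $t$. W.o.p.\ over the other entries, $t\mapsto\Phi(H(t))$ is smooth for $|t|\le N^{-1/3}$, and its first three derivatives are at most $N^{Cc_1}$. The constant $C$ is absolute.
\end{lem}

\begin{proof}
W.o.p.\ each $H(t)$ differs from a matrix covered by Proposition \ref{prop:local} in at most $r+2$ entries, each by $O(N^{-1/3})$. By part (iii) and a Neumann series, all entries of $(H(t)-z)^{-1}$ are $O(1)$ for $|\operatorname{Re}z|\le3$ and $\operatorname{Im}z=\varphi^3/N$. Hence the unit eigenvectors of $H(t)$ have entries $\preceq N^{-1/2}$, and every interval of length $1/N$ contains $\preceq1$ eigenvalues.

Fix a real $t_0$. If $Q>2N^{c_1}$ at $t_0$, then $\Phi$ vanishes near $t_0$. Otherwise $\Delta\ge N^{-c_1/2}/2$ at $t_0$. On the circle $|z-\lambda_i(t_0)|=N^{-1-c_1}$ the resolvent entries are then $\preceq N^{c_1}$. By a Neumann series this persists for complex $t$ with $|t-t_0|\le N^{-2c_1}$.

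For such $t$, the circle therefore encloses a single eigenvalue $\lambda_i(t)$, which is analytic in $t$. By the Schwarz lemma, $|\lambda_i(t)-\lambda_i(t_0)|\le N^{-1-2c_1}$ when $|t-t_0|\le N^{-3c_1}$. On this smaller disc, the formulas
\[
w_a^2=\frac{N}{2\pi\ii}\oint(z-H(t))^{-1}_{aa}\dd z,\qquad Q=\frac1{2\pi\ii N^2}\oint\frac{\tr(H(t)-z)^{-1}}{(z-\lambda_i(t))^2}\dd z
\]
extend $w_a^2$ and $Q$ to analytic functions that are $\preceq N^{2c_1}$. Cauchy's estimates bound their first three derivatives at $t_0$ by $N^{12c_1}$. Finally, $\Phi$ is a smooth function of $Q$, $r^{-1}|w_U|^2$ and $(w_a^2)_{a\in A}$, and its first three derivatives in these variables are at most $N^{Cc_1}$. The chain rule completes the proof.
\end{proof}

\section{Deterministic lemma}

\begin{lem}\label{lem:det}
Let $T(\zeta)$ be a symmetric $K\times K$ matrix that is analytic on a closed disc centered at $0$ of radius at least $2$, and real for real $\zeta$. Suppose that $T=-I+o(1)$ uniformly on the disc, and let $y\in\R^K$ satisfy $|y|=o(1)$. Put $T_\pm=T\pm yy^T/\zeta$. Then $\zeta\det T_\pm$ has exactly one zero $\zeta_*$ in the disc. It is real and $o(1)$. The residue of $T_\pm^{-1}$ at $\zeta_*$ is $\mp\tilde y\tilde y^T$, where $\tilde y=y+o(|y|)$.
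\end{lem}

\begin{proof}
Let $k(\zeta)=\zeta\pm y^TT^{-1}y$. The rank one update formulas read
\[
\zeta\det T_\pm=k\det T,\qquad T_\pm^{-1}=T^{-1}\mp\frac{T^{-1}yy^TT^{-1}}{k}.
\]
Since $k(\zeta)=\zeta+o(1)$ uniformly, Rouch\'e's theorem gives a unique zero $\zeta_*=o(1)$. It is real by conjugation symmetry. Cauchy's estimate gives $k'(\zeta_*)=1+o(1)$. We may therefore take $\tilde y=-k'(\zeta_*)^{-1/2}\,T(\zeta_*)^{-1}y$.
\end{proof}

\end{document}
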